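# Riemann–Roch without projective hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Riemann–Roch theorem, in the form given in SGA 6, for every proper local complete intersection morphism of quasi-compact quasi-separated schemes. No projectivity, global factorization, resolution property or regularity is assumed. This solves the problem posed by Grothendieck in SGA 6, XIV §2. The theorem also holds for derived algebraic spaces and for higher K-groups. The proof reduces the formula for the Adams operation $\psi^2$ to the case of a double cover, using a derived Hilbert scheme of two points. The same geometry gives Riemann–Roch in Hochschild homology. We also show that the theorem fails for finite flat maps.

## 1. Introduction

Alonso, Jeremías and Lipman [AJL] constructed a transitive fundamental class in Hochschild homology for flat maps. They asked how their theory relates to Hodge cohomology, Todd classes and Riemann–Roch, and noted that it does not cover all local complete intersection (lci) maps. Behind these questions is an older one: for which proper maps does the direct image, corrected by a Todd class, respect weights? For lci maps in algebraic K-theory, this is Grothendieck's problem of the Riemann–Roch formula without projective hypotheses [SGA6, XIV §2].

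### Previous results

- [SGA6, VIII] proves the formula for projective lci morphisms over a base with an ample line bundle. A derived version is in [Kh2, §6].
- Fulton and Gillet [FG] removed projectivity from the homological theorem of Baum–Fulton–MacPherson, and hence from the formula for smooth varieties. Navarro and Navarro [NN] treated proper maps between smooth schemes over a finite-dimensional noetherian base. Khan [Kh1] treated derived stacks, without global factorizations. These theorems concern coherent sheaves or homotopy K-theory $KH$.
- Without homotopy invariance, there are Gysin maps for regular immersions [Ta] and duality for smooth projective morphisms [AHI].

The results for $KH$ do not settle Grothendieck's problem over a singular base. The theory $KH$ ignores nilpotents, and $K_0(Y)_{\mathbb Q}\to KH_0(Y)_{\mathbb Q}$ already has a kernel for a complex cuspidal cubic.

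### New results

Let $K_n(X)$ denote the K-groups of perfect complexes. Let $K_n(X)^{(i)}\subset K_n(X)_{\mathbb Q}$ be the Adams eigenspace of weight $i$. Let $\mathrm{Fil}^i$ be the $\gamma$-filtration on $K_0(X)_{\mathbb Q}$, with graded ring $\mathrm{Gr}(X)$. Let $\theta$ be Bott's class for $\psi^2$, so that $\theta(V)=\sum_i[\Lambda^iV]$ for a vector bundle $V$. These notions are recalled in §2.

**Theorem A.** *Let $f\colon X\to Y$ be a proper lci morphism of quasi-compact quasi-separated (qcqs) schemes or, more generally, a proper quasi-smooth morphism of qcqs derived algebraic spaces. Let $L_f$ be its cotangent complex and $T_f=L_f^\vee$.*

1. *For $n\ge0$ and $x\in K_n(X)$,*
$$\psi^2f_*x=f_*\big(\theta(L_f)^{-1}\,\psi^2x\big)\quad\text{in }K_n(Y)[\tfrac12].$$
2. *If $f$ has virtual relative dimension $d$, then $f_!:=f_*(\operatorname{td}(T_f)^{-1}\cdot-)$ maps $K_n(X)^{(i)}$ into $K_n(Y)^{(i-d)}$.*
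3. *In that case $f_*\mathrm{Fil}^i\subset\mathrm{Fil}^{i-d}$, the induced map on graded groups is $f_!$, and*
$$\operatorname{ch}(f_*x)=f_!\big(\operatorname{ch}(x)\operatorname{td}(T_f)\big)\quad\text{in }\mathrm{Gr}(Y),\qquad x\in K_0(X).$$

Part (3) is the statement asked for in SGA 6. The maps $f_!$ are transitive and satisfy base change and the projection formula, because $f_*$ does and the Todd class is multiplicative.

The main new ingredient is an identity of complexes. Let $h\colon H\to Y$ be the derived Hilbert scheme of two points of $X/Y$. Let $q\colon Z\to H$ be its universal family and $e\colon Z\to X$ the evaluation map. Put $F^{[2]}=q_*e^*F$.

**Theorem B.** *Let $f$ be as in Theorem A, of virtual relative dimension at least $1$. For every perfect complex $F$ on $X$, the natural square*
$$\begin{array}{ccc}\Lambda^2f_*F&\longrightarrow&h_*\Lambda^2(F^{[2]})\\ \downarrow&&\downarrow\\ f_*\Lambda^2F&\longrightarrow&h_*\big((\Lambda^2F)^{[2]}\big)\end{array}$$
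*is cartesian.*

Now let $k$ be a $\mathbb Q$-algebra. Then $HH_n(X/k)=\bigoplus_pH^{p-n}(X,\Lambda^pL_{X/k})$. Let $\operatorname{cl}\colon K_0\to HH_0$ be the Chern character. Let $f_*$ on Hochschild homology be induced by the direct image of perfect complexes.

**Theorem C.** *Let $f$ be as in Theorem A, defined over $k$ and of virtual relative dimension $d$. Then $f_*(\operatorname{cl}(\operatorname{td}T_f)^{-1}\cdot-)$ maps $H^r(X,\Lambda^pL_{X/k})$ into $H^{r-d}(Y,\Lambda^{p-d}L_{Y/k})$.*

For smooth proper varieties this goes back to Markarian and Ramadoss; see [Ra].

Finally, "lci" cannot be replaced by "flat".

**Theorem D.**

1. *There is a finite flat map $f\colon X\to Y$ of degree $4$ between projective $\mathbb Q$-schemes with $f_*\mathrm{Fil}^3\not\subset\mathrm{Fil}^3$. No class $w\in K_0(X)_{\mathbb Q}$ satisfies $\psi^2f_*=f_*(w\,\psi^2(-))$.*
2. *Over any field of characteristic $2$, there are a finitely generated domain $A$ and a finite free $A$-algebra $B$ whose trace has no $\Omega_A^\bullet$-linear extension $\Omega^\bullet_B\to\Omega^\bullet_A$.*

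Part (2) answers negatively the existence question raised in [St, de Rham Cohomology, "Trace maps on de Rham complexes"].

**Credit and scope.** The idea of deriving Adams–Riemann–Roch from permutations of the factors of a power of $X$ is due to Nori [No]. It requires the order of the permutation to be invertible on the base. Theorem B replaces it by an argument valid over $\mathbb Z$ and for singular maps. Formulas for the cohomology of powers of $F^{[2]}$, for line bundles on complex surfaces, are due to Danila and Scala; see [Sc]. We do not prove the formula for odd $\psi^k$ with only $k$ inverted. Nor do we compare the direct image in Theorem C with the explicit construction in [AJL].

## 2. Preliminaries

### 2.1. Conventions

Algebraic spaces are derived (built from animated rings) and qcqs. Functors, fibre products and zero loci are derived. We write $\mathrm{QC}(X)$ for the category of quasi-coherent complexes, and $K(X)$ for the K-theory space of $\mathrm{Perf}(X)$.

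A map is *quasi-smooth* if it is locally the zero locus of $c$ functions on a relative affine space $\mathbb A^m$. Its virtual dimension is then $m-c$. For ordinary schemes, quasi-smooth means lci in the sense of SGA 6 [KR, §2].

We use the following standard facts [SAG; Kh2, §§1–2].

- Direct images commute with colimits and arbitrary base change, and satisfy the projection formula.
- Proper quasi-smooth maps preserve perfect complexes.
- Perfect complexes generate $\mathrm{QC}(X)$.
- K-theory satisfies localization and Nisnevich excision, and every $X$ is built from affines by finitely many Nisnevich squares.

### 2.2. Exterior powers

There are derived functors $\Lambda^i$ and $\mathrm{Sym}^i$ on $\mathrm{QC}(X)$ [Il, I.4; BGMN, §2]. They extend the usual functors on vector bundles and are $i$-excisive. They preserve filtered colimits and perfect complexes, and commute with pullback. We need three further facts.

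**(P1)** We have $\Lambda^2(F\oplus G)=\Lambda^2F\oplus(F\otimes G)\oplus\Lambda^2G$. The middle term is called the cross effect. A reduced $2$-excisive functor with zero cross effect is exact.

**(P2)** Let $\phi\colon P_1\to P_0$ be a map of finite projective modules over an ordinary ring. Naturally in the ring and in $\phi$, the object $\Lambda^2(\operatorname{cone}\phi)$ is the complex
$$\Gamma^2P_1\xrightarrow{1\otimes\phi}P_1\otimes P_0\xrightarrow{\phi\wedge1}\Lambda^2P_0 .$$
Here $\Gamma^2$ denotes symmetric tensors [Il, I.4.3].

**(P3)** An $i$-excisive functor $P$ between small idempotent-complete stable $\infty$-categories induces a map $[P]$ of K-theory spaces, functorially [BGMN, Theorem 1.1]. A cofibre sequence $P'\to P\to P''$ gives $[P]=[P']+[P'']$. To see this, regard the sequence as a single functor to the arrow category and apply Waldhausen additivity.

### 2.3. Weights

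The next proposition is known. We include the argument to fix the generality.

**Proposition 2.1.**

1. *$K(X)$ is naturally a $\lambda$-ring up to homotopy, with $\lambda^i=[\Lambda^i]$ and $\psi^2=[\otimes^2]-2[\Lambda^2]$. On $K_0$, the operation $\psi^{-1}$ is duality, and $\sum_i[\mathrm{Sym}^iF]t^i=\lambda_{-t}([F])^{-1}$.*
2. *Classes of rank zero in $K_0(X)$ are nilpotent.*
3. *$K_n(X)_{\mathbb Q}=\bigoplus_{i\ge0}K_n(X)^{(i)}$, with $\psi^k=k^i$ on the $i$th summand. The weight zero part of a class in $K_0$ is its rank.*

*Proof.* (1) By a theorem of Bhatt and Lurie, $K$ on animated rings is left Kan extended from smooth $\mathbb Z$-algebras [EHKSY, Appendix A]. The indexing categories are sifted, so the same holds for $K^r$. Since $K$ is a Nisnevich sheaf, natural maps $K^r\to K$ on all algebraic spaces are the same as such maps on smooth $\mathbb Z$-schemes.

By Riou [Ri, Theorem 1.1.4], homotopy classes of the latter correspond bijectively to natural maps $K_0^r\to K_0$ on smooth $\mathbb Z$-schemes. By Jouanolou's trick, these are determined on affines. Thus the usual operations lift to $K$, with all their identities. On $K_0$ of a ring, the maps $[\Lambda^i]$, $[\mathrm{Sym}^i]$ and $[\otimes^2]$ are polynomial. They are therefore determined by their values on projective modules [BGMN, §3], which gives the stated formulas.

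(2) This is classical for affine $X$. Let $U\subset X$ be open, and let $V\to X$ be étale and an isomorphism over $C=X\setminus U$. Suppose $x$ is nilpotent on $U$ and on $V$. A power of $x$ lifts to $K_0(X\text{ on }C)=K_0(V\text{ on }C)$, where $x$ acts nilpotently. So $x$ is nilpotent, and we conclude by induction.

(3) On smooth $\mathbb Z$-schemes, [Ri, §5.3] splits the presheaf of spectra $K_{\mathbb Q}$ as $\bigoplus_iK^{(i)}$, with $\psi^k\simeq k^i$ on $K^{(i)}$. Negative weights vanish there, and weight zero is the rank. The splitting passes to all affines by left Kan extension. It then passes to all $X$ by Nisnevich excision, since finite limits commute with filtered colimits. ∎

Write $x_j$ for the weight $j$ component of $x\in K_0(X)_{\mathbb Q}$. Define polynomials $p_j$ by
$$\sum_{j\ge1}p_j(u)\frac{z^j}{j!}=\log\big(1+u(e^z-1)\big).$$
The leading term of $p_j$ is $(-1)^{j-1}(j-1)!\,u^j$. Recall that $\gamma_u=\lambda_{u/(1-u)}$ and $\log\lambda_t=\sum_k(-1)^{k-1}\psi^kt^k/k$. For $x$ of rank zero, these identities give
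$$\gamma_u(x)=\exp\sum_{j\ge1}p_j(u)\,x_j.\tag{2.1}$$

It follows that $\gamma^i(x)$ has weights at least $i$. Conversely, if $x$ has pure weight $j\geq1$, the coefficient of $u^j$ in $\log\gamma_u(x)$ shows that $x\in\mathrm{Fil}^j$. Thus
$$\mathrm{Fil}^i=\bigoplus_{j\ge i}K_0(X)^{(j)}.$$
We use this to identify $\mathrm{Gr}(X)$ with $K_0(X)_{\mathbb Q}$. The leading terms in (2.1) show that Grothendieck's Chern character becomes $\operatorname{ch}_j(x)=x_j$.

The multiplicative class attached to a series $\exp(\sum_{j\ge1} a_jz^j)$ is $x\mapsto\exp(\sum a_j\,j!\,x_j)$. In particular, $\operatorname{td}(L^\vee)$ is the class of $L$ attached to $z/(e^z-1)$.

### 2.4. Bott's class

Let $L$ be perfect, of homological Tor-amplitude $[0,1]$ and rank $d$. Let $\pi\colon\mathbb P(L)\to X$ classify maps from $L$ to a line bundle that are surjective on $\pi_0$. The map $\pi$ is proper and quasi-smooth. If $d\ge1$, the natural maps are equivalences
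$$\mathrm{Sym}^nL\simeq\pi_*\mathcal O(n)\qquad(n\ge0).\tag{2.2}$$

This is a case of [Ji], and can be seen as follows. Locally, $\mathbb P(L)$ is the zero locus of $c<m$ linear forms in $\mathbb P^{m-1}$. The Koszul resolution of $\mathcal O(n)$ involves only the sheaves $\mathcal O(n-i)$ with $i\le c$, which have no higher cohomology. Its direct image is the degree $n$ part of the Koszul algebra on these forms, and that algebra is $\mathrm{Sym}\,L$.

Put $s_t(L)=\sum_n[\mathrm{Sym}^nL]t^n$ and $\xi=[\mathcal O(1)]$. For $d\ge1$, we get $s_t(L)=\pi_*(1-t\xi)^{-1}$. Since $\xi-1$ is nilpotent,
$$s_t(L)\in K_0(X)[t,(1-t)^{-1}].$$
Adding a trivial bundle to $L$ shows that this holds for every $d$.

So $s_{-1}(L)\in K_0(X)[\frac12]$ is defined. It has rank $2^{-d}$ and is therefore a unit. We define $\theta(L)=s_{-1}(L)^{-1}$. This class is multiplicative in cofibre sequences and equals $\sum[\Lambda^iL]$ for a vector bundle. By construction,
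$$\theta(L)^{-1}=\pi_*(1+\xi)^{-1}\qquad(d\ge1).\tag{2.3}$$

We also have $s_t(L)^{-1}=(1-t)^d\,\gamma_{t/(t-1)}([L]-d)$. Set $t=-1$ and apply (2.1). Rationally, $\theta(L)$ is then $2^d$ times the multiplicative class attached to $(1+e^z)/2$. The operation $\psi^2$ replaces $z$ by $2z$, so
$$\theta(L)\cdot\psi^2\operatorname{td}(L^\vee)=2^d\operatorname{td}(L^\vee).\tag{2.4}$$

## 3. The derived Hilbert square

### 3.1. Double covers

Let $\mathcal Q$ be the classical stack of finite locally free covers of degree $2$. It is smooth over $\mathbb Z$. If $\mathrm{Aff}$ is the affine group of the line, the universal cover is
$$\mathcal Z=\big[\operatorname{Spec}\mathbb Z[z,\bar z]/\mathrm{Aff}\big]\longrightarrow\big[\operatorname{Spec}\mathbb Z[z+\bar z,z\bar z]/\mathrm{Aff}\big]=\mathcal Q.$$

A *double cover* $q\colon Z\to H$ means a base change of this map. It has an involution $\sigma$ exchanging $z$ and $\bar z$. Put
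$$\mathcal A=q_*\mathcal O_Z,\qquad\mathcal D=\mathcal A/\mathcal O_H\cong\Lambda^2\mathcal A.$$
The map $1-\sigma$ induces $\delta\colon q^*\mathcal D\to\mathcal O_Z$, locally given by $z-\bar z$. Let $j\colon E\to Z$ be its zero locus. The following facts are read off from the universal cover.

**(Q1)** Restriction to the diagonal and to the graph of $\sigma$ gives $\mathcal O_{Z\times_HZ}\simeq\mathcal O_Z\times_{\mathcal O_E}\mathcal O_Z$. In particular, there is a cofibre sequence
$$(1,\sigma)_*q^*\mathcal D\to\mathcal O_{Z\times_HZ}\to\Delta_*\mathcal O_Z.$$

**(Q2)** The universal $E$ is $[\mathbb A^1/\mathrm{Aff}]=B\mathbb G_m$. The cover pulls back to the square-zero extension $\operatorname{Spec}(\mathcal O\oplus\mathcal D)$ over it. Its complement in $\mathcal Z$ is $\operatorname{Spec}\mathbb Z$, over which the cover splits.

### 3.2. The Hilbert square

Let $f\colon X\to Y$ be separated and quasi-smooth. Define $H=H_X$ as follows. A point with values in $T\to Y$ is a double cover $Z_T\to T$ together with a closed immersion $Z_T\to X\times_YT$ over $T$. Use the notation $h,q,e$ of the introduction, and put
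$$b=(e,e\sigma)\colon Z\to X\times_YX.$$

**Lemma 3.1.**

1. *$H$ is an algebraic space, separated and quasi-smooth over $Y$. It is proper over $Y$ if $X$ is. Its formation commutes with base change.*
2. *$E=\mathbb P(L_f)$, with $ej=\pi$ and $\mathcal D|_E=\mathcal O(1)$. The map $b$ is an isomorphism away from the diagonal.*
3. *If $X'$ is the zero locus of a function $g$ on $X$, then $H_{X'}$ is the zero locus of the section $e^*g$ of $\mathcal A$ on $H_X$.*
4. *For $X=\mathbb A^m_{\mathbb Z}$, the space $Z$ is the blow-up of the diagonal, with exceptional divisor $E$.*
5. *Let $r\colon U\to X$ be étale and separated. Let $H^\circ\subset H_U$ be the open locus of subschemes that embed in $X$. Then $H^\circ\to H_X$ is étale, and its fibre over $\zeta\subset X$ is the set of lifts $\zeta\to U$. The complement of $H^\circ$ consists of pairs of distinct geometric points with the same image in $X$.*

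*Proof.* The functor $H$ is open in the Weil restriction of $X\times\mathcal Z$ along $\mathcal Z_Y\to\mathcal Q_Y$. That Weil restriction is algebraic and locally of finite presentation. Its cotangent complex over $\mathcal Q_Y$ is $(q_*e^*L_f^\vee)^\vee$ [HKR, §2]. This has Tor-amplitude $[0,1]$, so $H$ is quasi-smooth over $Y$.

The classical truncation of $H$ is the usual Hilbert functor of two points. It is a separated algebraic space [Ry]. For proper $f$ it satisfies the valuative criterion, by taking flat closures. It is quasi-compact by (2). This proves (1).

By (Q2), a $T$-point of $E$ is a line bundle $N$ with a closed immersion $\operatorname{Spec}(\mathcal O_T\oplus N)\to X_T$. By the universal property of $L_f$, this is a point $x\in X(T)$ with a map $x^*L_f\to N$ that is surjective on $\pi_0$. A point of $Z\setminus E$ is a pair of disjoint sections. This proves (2).

Weil restriction preserves fibre products, which gives (3). It also preserves smooth and étale maps, by the cotangent formula. So in (4), $H$ is the classical Hilbert scheme, and the assertion is standard. In (5), $H^\circ$ is the Weil restriction of $Z\times_XU$ along $q$. The last assertion holds because $r$ is unramified. ∎

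**Lemma 3.2.** *If the virtual dimension of $f$ is at least $1$, then $\mathcal O_{X\times_YX}\to b_*\mathcal O_Z$ is an equivalence.*

*Proof.* This is clear away from the diagonal. We first show that near the diagonal it is étale local on $X$.

Let $U$ be as in Lemma 3.1(5). Let $V\subset U\times_YU$ be the open complement of $(U\times_XU)\setminus\Delta_U$. Then $b_U^{-1}(V)$ is the universal family over $H^\circ$. Consider the map
$$b_U^{-1}(V)\to Z\times_{X\times_YX}V$$
of étale spaces over $Z$. Over a pair of distinct geometric points $(x_1,x_2)$, both fibres are $r^{-1}(x_1)\times r^{-1}(x_2)$. Over a nonreduced subscheme at $x$, both fibres are $r^{-1}(x)$. So the map is an isomorphism.

We may therefore assume that $X$ is the zero locus of $g_1,\dots,g_c$ in $M=\mathbb A_Y^m$, with $c<m$. On the blow-up $Z_M$, the space $Z_X$ is the zero locus of a section of $(q^*\mathcal A)^c$. The inverse image of $X\times_YX$ is the zero locus of the section $(g_i(x),g_i(y))_i$ of $(\mathcal O^2)^c$. Evaluation at the two points, $q^*\mathcal A\to\mathcal O^2$, carries the first section to the second.

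By (Q1), after a change of basis this evaluation map is the natural map $\mathcal O\oplus\mathcal O(-E)\to\mathcal O\oplus\mathcal O$. The induced map of Koszul complexes is therefore, in each degree, a sum of maps $\mathcal O\to\mathcal O(iE)$ with $0\le i\le c$.

The centre of the blow-up has codimension $m$. Hence $b_{M*}\mathcal O(iE)=\mathcal O$ for $0\le i<m$. So each of these maps becomes an equivalence after applying $b_{M*}$. The direct image of the source Koszul complex is $\mathcal O_{X\times_YX}$, and the lemma follows. ∎

### 3.3. A function on a double cover

**Lemma 3.3.** *Let $q\colon Z\to H$ be any double cover, and let $g$ be a function on $Z$, with zero locus $W$. Let $H'\to H$ be the zero locus of $g$ viewed as a section of $\mathcal A$. Put $G=\Lambda^2_Z(\mathcal O_W)$. There is a cartesian square*
$$\begin{array}{ccc}\Lambda^2(q_*\mathcal O_W)&\xrightarrow{\ \rho\ }&\Lambda^2\mathcal A|_{H'}\\ \downarrow&&\downarrow\\ q_*G&\longrightarrow&q_*j_*j^*G.\end{array}$$
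*Here $\rho$ is induced by $Z\times_HH'\to W$, the left map is the natural one, and the bottom map is restriction.*

*Proof.* Everything commutes with base change. We may therefore take $H$ to be the total space of $\mathcal A$ over $\mathcal Q$. It has a smooth chart on which
$$R=\mathbb Z[z+\bar z,z\bar z,a,c]\subset S=\mathbb Z[z,\bar z,a,c],\qquad g=a+cz,\qquad\delta=z-\bar z.$$
Write $\bar v=\sigma v$.

By (P2), $\Lambda^2_R(S/g)$ is the complex $\Gamma^2_RS\to S\otimes_RS\to\Lambda^2_RS$, and $G=(S/g)[1]$. The left map of the square is induced by multiplication $S\otimes_RS\to S$.

The map $s\otimes s'\mapsto(ss',s\overline{s'})$ identifies $S\otimes_RS$ with
$$\{(u,v)\in S^2:\ u\equiv v\pmod\delta\}.$$
The submodule $\Gamma^2_RS$ is defined by the condition $v\in R$. Identify $\Lambda^2_RS$ with $R\delta$. The two differentials are then
$$(u,v)\mapsto(gu,\bar gv),\qquad(u,v)\mapsto gv-\overline{gv}.$$
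We compute the homology.

- The first differential is injective, so $\pi_2=0$.
- We have $gS\wedge S=(a,c)\Lambda^2_RS$. So $\rho$ identifies $\pi_0$ with $\Lambda^2\mathcal A|_{H'}$.
- The elements $g$ and $\bar g$ are non-associate primes of $S$. So a $1$-cycle has the form $(u,\bar gr)$ with $r\in R$. Subtracting the boundary of $(r,r)$ leaves $(u',0)$ with $u'\in\delta S$. This is a boundary exactly when $u'\in g\delta S$. So $\pi_1=\delta S/g\delta S$.

The fibre of $\rho$ is therefore $(\delta S/g\delta S)[1]$. Since $(g,\delta)$ is a regular sequence, the left map identifies it with the fibre of $(S/g)[1]\to(S/(g,\delta))[1]$.

This identifies two subsheaves of a coherent sheaf, so it descends from the chart to the stack. Passing to cofibres gives the square. ∎

## 4. Proof of Theorem B

For a map $g\colon S\to T$ and $G,G'\in\mathrm{QC}(S)$, define
$$\Phi_g(G)=\operatorname{fib}(\Lambda^2g_*G\to g_*\Lambda^2G),$$
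$$\Psi_g(G,G')=\operatorname{fib}\big(g_*G\otimes g_*G'\to g_*(G\otimes G')\big).$$
The maps are adjoint to those induced by the counit $g^*g_*\to1$. Both constructions commute with base change in $T$, and $\Psi_g$ is the cross effect of $\Phi_g$.

A commutative square $ga=a'g'$ and a map $a^*G\to G'$ induce $\Phi_g(G)\to a'_*\Phi_{g'}(G')$, compatibly with composition. The same holds for $\Psi$. In particular, the equality $fe=hq$ gives maps
$$\alpha_F\colon\Phi_f(F)\to h_*\Phi_q(e^*F),\qquad\beta_{F,F'}\colon\Psi_f(F,F')\to h_*\Psi_q(e^*F,e^*F').$$
Theorem B is the assertion about $\alpha$ in the following theorem.

**Theorem 4.1.** *If $f$ is proper and quasi-smooth of virtual dimension at least $1$, then $\alpha_F$ and $\beta_{F,F'}$ are equivalences for all perfect $F,F'$.*

The cones are perfect and commute with base change. So we may assume $Y=\operatorname{Spec}k$ with $k$ a field.

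We prove more in this case. Let $X$ be any separated quasi-smooth algebraic space over $k$, of virtual dimension at least $1$. We show that $\alpha$ and $\beta$ are equivalences for all $F,F'\in\mathrm{QC}(X)$. Put $C_X(F)=\operatorname{fib}(\alpha_F)$.

### Step 1. The map $\beta$ is an equivalence

Consider the commutative diagram
$$\begin{array}{ccccc}E&\xrightarrow{\ j\ }&Z&\xrightarrow{\ e\ }&X\\ {\scriptstyle j}\downarrow&&\downarrow{\scriptstyle\Delta}&&\downarrow{\scriptstyle\Delta}\\ Z&\xrightarrow{(1,\sigma)}&Z\times_HZ&\xrightarrow{e\times e}&X\times X.\end{array}$$
Push all structure sheaves forward to $X\times X$.

The left square becomes cartesian, by (Q1). The outer rectangle becomes cartesian too, because its horizontal maps $\pi$ and $b$ induce equivalences, by (2.2) and Lemma 3.2. Hence the right square becomes cartesian.

Tensor that square with $F\boxtimes F'$ and take global sections. By the Künneth and projection formulas, the result says that $\beta$ is an equivalence.

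By (P1), the functor $C_X$ is now exact. It preserves filtered colimits, and hence all colimits. If $X$ is affine, it follows that $C_X=0$ exactly when $C_X(\mathcal O_X)=0$. Since $\Lambda^2\mathcal O=0$, this means that the natural map
$$\Lambda^2_k\Gamma(X,\mathcal O)\to R\Gamma(H,\mathcal D)\tag{4.1}$$
is an equivalence.

### Step 2. Affine space

Let $X=\operatorname{Spec}P$ with $P=k[x_1,\dots,x_m]$. Let $I\subset P\otimes P=k[x,y]$ be the ideal of the diagonal.

Splicing the sequences $0\to\mathcal D^n\to\mathcal A\otimes\mathcal D^n\to\mathcal D^{n+1}\to0$ gives a resolution
$$0\to\mathcal D\to\mathcal A\otimes\mathcal D\to\mathcal A\otimes\mathcal D^2\to\cdots.$$
By Lemma 3.1(4), the map $\delta^n$ identifies $R\Gamma(H,\mathcal A\otimes\mathcal D^n)$ with $R\Gamma(Z,\mathcal O(-nE))=I^n$. Since $\sigma\delta=-\delta$, the differential becomes
$$d_n=1-(-1)^n\sigma\colon I^n\to I^{n+1}.$$
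Thus $R\Gamma(H,\mathcal D)$ is the complex $I\to I^2\to\cdots$.

Up to sign, (4.1) sends $a\wedge a'$ to $a\otimes a'-a'\otimes a$. So it identifies $\Lambda^2P$ with the image of $d_0$. It remains to prove that $\ker d_n=\operatorname{im}d_{n-1}$ for $n\ge1$.

If $2\ne0$ in $k$, then $d_nv=0$ implies $v=d_{n-1}(v/2)$.

Suppose $k$ has characteristic $2$. Put $u_i=x_i+y_i$ and $R=k[x_1y_1,\dots,x_my_m]$. The ring $k[x,y]$ is free over $R[u]$ on the monomials $x_S=\prod_{i\in S}x_i$, for $S\subset\{1,\dots,m\}$. The ideal $I^n$ consists of the elements of $u$-degree at least $n$. Each $d_n$ is the $R[u]$-linear map $1+\sigma$, and
$$(1+\sigma)x_S=\sum_{i\in S}u_i\,x_{S\setminus i}+(\text{terms with smaller }|S|).$$
The displayed sum is the Koszul differential $\partial$ for the sequence $u$. It is exact in positive $u$-degree.

Let $v\in I^n$ be $\sigma$-invariant, with $n\geq1$. Let $v_s$ be its component with the largest value $s=|S|$. Then $\partial v_s=0$. So $v_s=\partial w$ for some $w\in I^{n-1}$ involving only sets of size $s+1$. The element $v-(1+\sigma)w\in I^n$ is invariant and involves only sets of size less than $s$. Induction on $s$ proves the claim.

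Hence $C_{\mathbb A^m}=0$.

### Step 3. Zero loci in affine space

Suppose $X$ is affine and $C_X=0$. Let $X'=\operatorname{Spec}A'$ be the zero locus of a function $g$, and assume that $X'$ still has virtual dimension at least $1$. We show that $C_{X'}=0$.

Apply Lemma 3.3 to $e^*g$. Then $W=Z\times_XX'$, and $H'=H_{X'}$ by Lemma 3.1(3). Put $G_0=\Lambda^2_X(\mathcal O_{X'})$, so that $G=e^*G_0$. We obtain a diagram
$$\begin{array}{ccccc}\Lambda^2_kA'&\longrightarrow&R\Gamma(H,\Lambda^2q_*\mathcal O_W)&\longrightarrow&R\Gamma(H',\mathcal D)\\ \downarrow&&\downarrow&&\downarrow\\ R\Gamma(X,G_0)&\longrightarrow&R\Gamma(Z,e^*G_0)&\longrightarrow&R\Gamma(E,\pi^*G_0).\end{array}$$

The left square is cartesian because $C_X(\mathcal O_{X'})=0$. The right square is cartesian by Lemma 3.3. The bottom composite is pullback along $\pi$, which is an equivalence by (2.2). So the top composite is an equivalence, and that composite is the map (4.1) for $X'$.

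By induction, $C_U=0$ whenever $U$ is the zero locus of $c<m$ functions on $\mathbb A^m$.

### Step 4. The general case

We use a standard dévissage.

**Claim.** *Let $S$ be separated and quasi-smooth over $k$. The residue fields $\kappa(s)$, for $s\in S$, generate $\mathrm{QC}(S)$ under colimits and shifts. Consequently, equivalences in $\mathrm{QC}(S)$ can be tested on geometric fibres.*

Perfect complexes on $S$ have bounded coherent homotopy, so it is enough to generate coherent sheaves. We use noetherian induction on the support. After filtering, we may assume that the sheaf $M$ lives on its reduced support. Let $\eta$ be a generic point of that support. The target of $M\to\eta_*M_\eta$ is a sum of copies of $\kappa(\eta)$. Its kernel and cokernel are filtered unions of coherent sheaves with smaller support. This proves generation. If $M\otimes\kappa(s)=0$ for all $s$, it follows that $M\otimes\mathcal O_S=0$. The claim is proved.

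It therefore suffices to show that $C_X(\kappa(x))=0$ for each $x\in X$.

Choose an étale map $r\colon U\to X$, with $U$ as in Step 3, and a point $u$ over $x$ with $\kappa(u)=\kappa(x)$. Put $F=\kappa(u)\in\mathrm{QC}(U)$, so that $r_*F=\kappa(x)$. The map from $\operatorname{Spec}\kappa(u)$ to the classical truncation of $X$ is a monomorphism. Hence:

$(*)$ In each geometric fibre of $r$, the complex $F$ has nonzero fibre at no more than one point.

Let $\tilde r\colon H^\circ\to H_X$ be as in Lemma 3.1(5), and let $q^\circ\colon Z^\circ\to H^\circ$ be the universal family. Naturality gives a commutative diagram
$$\begin{array}{ccccc}\Phi_f(r_*F)&\xrightarrow{\ \alpha\ }&R\Gamma(H_X,\Phi_q(e^*r_*F))&\xrightarrow{(2)}&R\Gamma(H^\circ,\Phi_{q^\circ}(F|_{Z^\circ}))\\ {\scriptstyle(1)}\downarrow&&&&\|\\ \Phi_{fr}(F)&\xrightarrow{\ \alpha\ }&R\Gamma(H_U,\Phi_{q_U}(e_U^*F))&\xrightarrow{(3)}&R\Gamma(H^\circ,\Phi_{q^\circ}(F|_{Z^\circ})).\end{array}$$
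The lower $\alpha$ is an equivalence by Step 3. We show that (1), (2) and (3) are equivalences, using the Claim.

Note first that, for a finite set of points over a field carrying complexes $F_i$, the value of $\Phi$ is $\bigoplus_{i<i'}F_i\otimes F_{i'}$.

*Map (1).* Its cofibre is $f_*\Phi_r(F)$. Every geometric fibre of $\Phi_r(F)$ vanishes, by $(*)$.

*Map (2).* It comes from a map $\Phi_q(e^*r_*F)\to\tilde r_*\Phi_{q^\circ}(F|_{Z^\circ})$. We compute its fibre at a geometric point $\zeta$ of $H_X$.

- If $\zeta=\{x_1,x_2\}$ is reduced, it is the distributivity isomorphism
$$\Big(\bigoplus_{u_1\mapsto x_1}F_{u_1}\Big)\otimes\Big(\bigoplus_{u_2\mapsto x_2}F_{u_2}\Big)\to\bigoplus_{u_1,u_2}F_{u_1}\otimes F_{u_2}.$$
- If $\zeta$ is nonreduced, it is $\Phi_\zeta(\bigoplus_ss^*F)\to\bigoplus_s\Phi_\zeta(s^*F)$, where $s$ runs over the lifts $\zeta\to U$. By $(*)$, at most one $s^*F$ is nonzero. So this map is an equivalence.

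*Map (3).* At a geometric point $\{u_1,u_2\}$ outside $H^\circ$, the fibre of $\Phi_{q_U}(e_U^*F)$ is $F_{u_1}\otimes F_{u_2}$. This vanishes by $(*)$. So the complex is the direct image of its restriction to $H^\circ$.

The upper $\alpha$ is therefore an equivalence. This proves Theorem 4.1 and Theorem B. ∎

## 5. Proof of Theorem A

Write $\psi=\psi^2$. For any proper quasi-smooth $g$, (P3) and Proposition 2.1 give
$$\psi g_*-g_*\psi=[G\mapsto\Psi_g(G,G)]-2[\Phi_g].$$

**Virtual dimension at least $1$.** Apply this identity to $f$ and to $q$. By Theorem 4.1, for $x\in K_n(X)$,
$$\psi f_*x-f_*\psi x=h_*(\psi q_*-q_*\psi)\,e^*x.\tag{5.1}$$

We compute the right side. Let $D$ be the class of $\mathcal D$, on $H$ or on $Z$. By (Q1), we have $q^*q_*y=y+D\sigma^*y$ for $y\in K_n(Z)$. Also $q_*q^*=1+D$ and $q_*\sigma^*=q_*$. Therefore
$$(1+D)\,\psi q_*y=q_*\psi(q^*q_*y)=q_*(\psi y+D^2\sigma^*\psi y)=(1+D^2)\,q_*\psi y.$$

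Since $D-1$ is nilpotent, $1+D$ is a unit in $K_0(H)[\frac12]$. Moreover $j_*j^*=1-D$ and $j^*D=\xi$. Hence
$$\psi q_*y-q_*\psi y=q_*\Big(\frac{D^2-D}{1+D}\,\psi y\Big)=-q_*j_*\Big(\frac{\xi}{1+\xi}\,j^*\psi y\Big).$$

Substitute this in (5.1), and use $ej=\pi$, $hqj=f\pi$ and $\pi_*1=1$. We obtain
$$\psi f_*x=f_*\Big(\Big(1-\pi_*\frac{\xi}{1+\xi}\Big)\psi x\Big)=f_*\Big(\pi_*\Big(\frac1{1+\xi}\Big)\psi x\Big).$$
By (2.3), this is part (1).

**Arbitrary virtual dimension.** Let $p\colon\mathbb P^m_X\to X$ be the projection. Choose $m\geq1$ so large that $fp$ has virtual dimension at least $1$. Then part (1) holds for $p$ and for $fp$. We have $p_*p^*x=x$ and $\theta(L_{fp})=\theta(L_p)\,p^*\theta(L_f)$. Thus
$$\psi f_*x=\psi(fp)_*p^*x=f_*\Big(\theta(L_f)^{-1}\,p_*\big(\theta(L_p)^{-1}\psi p^*x\big)\Big)=f_*\big(\theta(L_f)^{-1}\psi x\big).$$
This proves (1).

**Parts (2) and (3).** Put $\tau=\operatorname{td}(T_f)$. Part (1) and (2.4) give
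$$\psi f_!x=f_*\big(\theta(L_f)^{-1}\,\psi(\tau)^{-1}\,\psi x\big)=2^{-d}f_!\,\psi x.$$
So $f_!$ lowers weights by $d$, which is (2).

By definition, $f_*x=f_!(\tau x)$, and $\tau$ is $1$ plus terms of positive weight. Part (3) now follows from the descriptions of $\mathrm{Fil}^i$ and $\operatorname{ch}$ in §2.3. ∎

## 6. Proof of Theorem C

We use the standard formalism of twisted Hochschild homology [BN]. For a $k$-space $W$ with an involution $\sigma$, let $HH(W,\sigma)$ be the Hochschild homology of $\mathrm{Perf}(W)$ with coefficients in the bimodule $\sigma^*$. It is the ring of functions on the derived fixed locus. Equivariant $k$-linear exact functors induce maps on these groups, additively in cofibre sequences. Tensoring with an equivariant perfect complex acts as multiplication by its class.

Edgewise subdivision is an isomorphism
$$\mathrm{sd}\colon HH(X/k)\to HH(X\times_kX,\mathrm{swap}).$$
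It carries the map induced by a functor to the map induced by its external square. The ring endomorphism $\psi=\Delta^*\mathrm{sd}$ is the second Adams operation [Mc]. It acts by $2^p$ on $H^r(X,\Lambda^pL_{X/k})$ [Lo, §4.5]. Decomposing $F\otimes F$ under the swap gives $\psi\operatorname{cl}=\operatorname{cl}\psi^2$.

Assume first that $d\ge1$, and regard $b$ as an equivariant map $Z\to X\times_kX$. Base change and Lemma 3.2 give an equivariant equivalence $\Delta_Y^*(f\times f)_*\simeq(hq)_*b^*$. For $a\in HH_*(X/k)$, it follows that
$$\psi f_*a=(hq)_*\,b^*\mathrm{sd}(a).$$

The involution $\sigma$ is trivial on $E$, and $\sigma\delta=-\delta$. So on $HH(Z,\sigma)$, the operator $j_*j^*$ is multiplication by the unit $1+q^*\operatorname{cl}(D)$. Also $bj=\Delta\pi$ equivariantly. Therefore, by (2.3),
$$\psi f_*a=f_*\pi_*\big((1+\operatorname{cl}\xi)^{-1}\pi^*\psi a\big)=f_*\big(\operatorname{cl}(\theta(L_f))^{-1}\,\psi a\big).$$

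The projective space argument of §5 removes the assumption on $d$. By (2.4), the map in Theorem C then multiplies $\psi$-eigenvalues by $2^{-d}$. It preserves Hochschild degree, so it lowers both $p$ and $r$ by $d$. ∎

## 7. Proof of Theorem D

### Part (1)

Let $A=\mathbb Q[u_1,u_2,u_3]/(u_1,u_2,u_3)^2$. Define $B=A\oplus Ax_1\oplus Ax_2\oplus Ax_3$ by
$$x_ix_j=0\quad(i\ne j),\qquad x_i^2=u_ix_{i+1},$$
with indices modulo $3$. All triple products of the $x_i$ vanish, so $B$ is a commutative associative algebra.

Let $C$ be an elliptic curve over $\mathbb Q$, let $T=C^3$, and let $f\colon X=T_B\to Y=T_A$. Let $\eta_i\in H^1(T,\mathcal O)$ be a nonzero class pulled back from the $i$th factor. Put $\eta=\eta_1\eta_2\eta_3\ne0$.

The line bundle $N_i=\exp(x_i\eta_i)$ is pulled back from $C_B$. We have $HH_0(C_B)=H^0(\mathcal O)\oplus H^1(\Omega^1)$, and $d\colon H^1(C,\mathcal O)\to H^1(C,\Omega^1)$ vanishes. So $\operatorname{cl}(N_i)=1\pm dx_i\otimes\eta_i$.

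Put $x=\prod_i([N_i]-1)\in\mathrm{Fil}^3$. By the Künneth formula,
$$\operatorname{cl}(f_*x)=\pm\operatorname{Tr}_{B/A}(dx_1\,dx_2\,dx_3)\otimes\eta\ \in\ HH_3(A)\otimes H^3(T,\mathcal O).$$
The map $\operatorname{cl}$ respects weights. So if $f_*x\in\mathrm{Fil}^3$, the first factor must lie in $\Omega^3_A\subset HH_3(A)$.

The class $dx_1dx_2dx_3$ is the antisymmetrization of $1\otimes x_1\otimes x_2\otimes x_3$ in the last three factors. The transfer is the generalized matrix trace [Lo, §1.2]:
$$b_0\otimes\dots\otimes b_3\longmapsto\sum(b_0)_{i_0i_1}\otimes(b_1)_{i_1i_2}\otimes(b_2)_{i_2i_3}\otimes(b_3)_{i_3i_0}.$$
In the basis $1,x_1,x_2,x_3$, the matrix of $x_i$ has the entry $1$ in position $(i,0)$ and the entry $u_i$ in position $(i+1,i)$. All other entries are zero. The trace is therefore
$$-1\otimes(u_3\otimes u_2\otimes u_1+u_2\otimes u_1\otimes u_3+u_1\otimes u_3\otimes u_2).$$

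The normalized Hochschild complex of $A$ has no $4$-chains of $u$-degree $3$, so no boundaries can alter this cycle. It is not antisymmetric, so its class does not lie in $\Omega^3_A$. Hence $f_*x\notin\mathrm{Fil}^3$.

Now suppose $\psi^2f_*=f_*(w\,\psi^2(-))$. Evaluating at $1$ and taking ranks shows that $w$ has rank $1$. Since $X$ is projective of dimension $3$, we have $\mathrm{Fil}^4=0$ on $X$ [SGA6, VI §6]. So $w\,\psi^2x=8x$, and $f_*x$ has weight $3$. This is a contradiction.

### Part (2)

Let $k$ have characteristic $2$. Let $A\subset k[s_1,s_2,s_3,t_1,t_2,t_3]$ be the subalgebra generated by the nine products $s_it_j$. Put $s=s_1s_2s_3$, $t=t_1t_2t_3$ and
$$B_0=A[x_1,x_2,x_3]/(x_i^3-s_i^3t)_{i=1,2,3}.$$
Make $M=A^3$ a $B_0$-module by $x_ie_j=s_it_je_{j+1}$, with indices modulo $3$. Let $B=B_0\oplus M$ with $M^2=0$. Then $B$ is free over $A$, and $\operatorname{Tr}(x_1x_2x_3)=3st=st$.

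Suppose $\Theta\colon\Omega^\bullet_{B/k}\to\Omega^\bullet_{A/k}$ is an $\Omega^\bullet_{A/k}$-linear extension of the trace. Over the fraction field of $A$, we have $dx_i=x_i\,d\log(s_i^3t)$. Put $\ell_i=d\log s_i$ and $m_j=d\log t_j$. By linearity, the image of $\Theta(dx_1dx_2dx_3)$ among rational forms in the variables $s_i,t_j$ is
$$st\bigwedge_{i=1}^3(\ell_i+m_1+m_2+m_3).\tag{7.1}$$

This form has degree $1$ in each of the six variables. In that multidegree, the image of $\Omega^3_{A/k}$ consists of the forms
$$\sum_{\tau\in S_3}c_\tau\bigwedge_{i=1}^3 d(s_it_{\tau(i)})=st\sum_{\tau\in S_3} c_\tau\bigwedge_{i=1}^3(\ell_i+m_{\tau(i)}),\qquad c_\tau\in k.\tag{7.2}$$

Compare (7.1) and (7.2). The coefficient of $\ell_1\wedge\ell_2\wedge m_3$ gives $c_{\mathrm{id}}+c_{(12)}=1$. The coefficient of $m_1\wedge m_2\wedge\ell_3$ gives $c_{\mathrm{id}}-c_{(12)}=0$. These equations are inconsistent in characteristic $2$. ∎
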